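# Ricci Flow Singularities Modeled on Asymptotically Conical Ricci-flat Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an asymptotically conical Ricci-flat manifold that is infinitesimally rigid up to scale, and whose decay rate lies in an explicit range, is a type II singularity model of a closed Ricci flow. No symmetry or stability is assumed. We find the exact blow-up rates of the Riemann, Ricci and scalar curvatures, and give a criterion for continuing the flow past the singularity. The theorem applies to the metrics of Candelas–de la Ossa and Bryant–Salamon, and to those of Stenzel and Böhm outside low dimensions. In particular, every closed six-manifold carries a Ricci flow that contracts a two-sphere to a conifold point and then performs the Atiyah flop, with bounded scalar curvature throughout.

## 1. Introduction

Let $g(t)$, $t\in[-T,0)$, solve the Ricci flow $\partial_tg=-2Rc$ on a closed manifold and become singular at $t=0$. The singularity is *type I* if $|t|\max|Rm|$ stays bounded, and *type II* otherwise. Rotationally symmetric type II singularities were constructed in [GZ08, AIK15].

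Stolarski [S19] found a different mechanism. His doubly-warped flows on $N^p\times S^{q+1}$, $q\ge10$, approach a Ricci-flat cone at the parabolic scale. He predicted from formal asymptotics that they approach Böhm's Ricci-flat metric [B99] at the curvature scale, and that their scalar curvature is at most type I and possibly bounded. The preprint [O26a] proves the scalar curvature bound, with two-sided rates for $|Rm|$, when $p=2$ and both $q$ and the mode index are sufficiently large. It does not identify the limit at the curvature scale. According to [O26b], singularities with bounded scalar curvature do not occur in dimension four.

These works raise the question of which Ricci-flat manifolds model Ricci flow singularities, and of what happens after the singular time. We give a general criterion.

Let $(X^n,g_X)$ be complete, Ricci-flat and asymptotic to a cone $(\mathcal C,g_{\mathcal C})=((0,\infty)\times\Sigma,\,dr^2+r^2g_\Sigma)$. This means that $g_X-g_{\mathcal C}=O(r^{-\delta})$ in a chart at infinity, for some $\delta>0$. Here $S=O(r^a)$ means $|\nabla^jS|\lesssim r^{a-j}$ for all $j$. A compact group $G$, possibly trivial, is allowed to act isometrically on $X$ and $\Sigma$, compatibly with the chart.

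A *Jacobi field* is a symmetric 2-tensor in the kernel of the Lichnerowicz Laplacian $L_X=\Delta+2Rm$. Choose an invariant solution $u=\frac12r^2+O(r^{2-\delta})$ of $\Delta u=n$, and set
$$V=\nabla u,\qquad Z=2g_X-\mathcal L_Vg_X .$$
Then $Z$ is the trace-free, divergence-free Jacobi field that represents scaling. We always use the chart in which $V=r\partial_r$ (appendix A).

**Definition 1.1.** Let $\gamma_*=\min(\gamma,n-\gamma)$. We call $X$ *rigid of rate $\gamma$* if $\gamma_*\ge2$ and, for some $0<\theta<\epsilon<\min(2,|n-2\gamma|)$,

(a) $Z=r^{-\gamma}\phi+O(r^{-\gamma-\epsilon})$, where $\phi\ne0$ is parallel along the rays of $\mathcal C$;

(b) every $G$-invariant Jacobi field that is $O(r^{2-\gamma_*-\theta})$ is a multiple of $Z$.

Our main result realizes every such manifold as a singularity model.

**Theorem 1.2.** *Let $X$ be rigid of rate $\gamma$. Let $M$ be a closed $G$-manifold containing a large truncation $\{r\le r_0\}$ of $X$ as an invariant domain, for instance its double. Let $k>\gamma_*/2$ be an integer and put $K=k/\gamma_*$. Then there is a $G$-invariant Ricci flow $g(t)$, $t\in[-T,0)$, on $M$ such that the following hold as $t\to0$.*

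1. *$(M,g(t))$ converges to a compact space $(M_0,g(0))$ with one conical point $o$ modeled on $\mathcal C$. The convergence is Gromov–Hausdorff, and smooth away from $o$. The parabolic rescalings at $o$ converge to the static cone $\mathcal C$.*
2. *For a constant $c>0$, $(M,c|t|^{-2K}g(t))$ converges to $(X,g_X)$ in the smooth pointed sense.*
3. *$\max|Rm|\sim|t|^{-2K}$ and $\max|Rc|\sim|t|^{-1}$.*
4. *$1+\max|R|\sim1+|t|^{2K-2}$. In particular, $R$ is bounded if and only if $k\ge\gamma_*$.*

**Theorem 1.3.** *Let $X^+$ also be rigid, with the same cone and the same $G,\gamma,\theta,\epsilon$. Suppose that its tensor $\phi^+$ is a positive multiple of $(-1)^k\phi$. Form $M^+$ from $M$ by replacing the truncation of $X$ with that of $X^+$.*

*Then the flow in theorem 1.2 can be chosen to continue as a Ricci flow $g(t)$, $t\in(0,T]$, on $M^+$. The combined flow is smooth away from $(o,0)$, and (1)–(3) also hold as $t\searrow0$. If $k\ge\gamma_*$, then $R$ is bounded on all of $[-T,T]$.*

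For even $k$ one may always take $X^+=X$. The first application uses no symmetry.

**Corollary 1.4.** *Let $M$ be a closed six-manifold, $S\subset M$ an embedded two-sphere with trivial normal bundle, and $k\ge2$ an integer. There is a Ricci flow on $M$ with bounded scalar curvature and $\max|Rm|\sim|t|^{-k}$ that contracts $S$, up to isotopy, to a conifold point. Its singularity model is the Calabi–Yau metric of Candelas–de la Ossa on $\mathcal O(-1)^{\oplus2}\to\mathbb{CP}^1$. The flow continues with bounded scalar curvature, on $M$ if $k$ is even and on the Atiyah flop of $M$ if $k$ is odd.*

The flop is taken with respect to any chosen identification of a neighborhood of $S$ with $\mathcal O(-1)^{\oplus2}$. Thus Ricci flow can flop any $(-1,-1)$-curve in a compact complex threefold. Kähler–Ricci flow cannot do this, since it preserves the area of such a curve.

Wang [W12] showed that a singularity with bounded scalar curvature satisfies $\limsup t^2\max|Rm|>0$. The case $k=2$ shows that this exponent is sharp.

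**Corollary 1.5.** *Theorem 1.2 applies to the following metrics, with $G$ as in section 7.*

| metric | $X$ | $n$ | $\gamma$ |
|---|---|---|---|
| Bryant–Salamon, $G_2$ | $S^3\times\mathbb R^4$ | $7$ | $3$ |
| Bryant–Salamon, $G_2$ | $\Lambda^2_-S^4$, $\Lambda^2_-\mathbb{CP}^2$ | $7$ | $4$ |
| Bryant–Salamon, $Spin(7)$ | spinor bundle of $S^4$ | $8$ | $10/3$ |
| Stenzel | $T^*S^m$, $m\ge4$ | $2m$ | $2m/(m-1)$ |
| Böhm | $\mathbb R^{q+1}\times S^p$, $p,q\ge2$, $p+q\ge10$ | $p+q+1$ | $\gamma_-$ or $\gamma_+$ |

*Here $2\gamma_\pm=n-2\pm\sqrt{(n-2)(n-10)}$, and $\gamma=\gamma_-$ whenever $q\ge9$.*

In the last row we may take $M=S^p\times S^{q+1}$. The flow is then doubly warped, so $S^p$ can be replaced by any closed positive Einstein manifold $N^p$. This gives flows with the exponents of [S19] and with the singularity model and scalar curvature behavior predicted there. We do not claim that they coincide with the particular solutions of [S19].

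The precedent in mean curvature flow is Velázquez's symmetric solution [V94]. Its mean curvature was bounded in [S23], and it was continued past the singular time in [ADS21]. Our proof borrows three ideas:

- Correctors from the iterated kernel of the linearized operator appear in [MRR15, C17].
- Weighted parabolic estimates are proved by blow-up and Liouville theorems in [BK17, SS26].
- The tensor $Z$ is used for ALE spaces in [BH23].

The main new step is a linear estimate in which the scale of $X$ acts as a Lagrange multiplier. It loses no power of the scale, whether or not $Z\in L^2$, and it allows the cone to be only marginally stable, as the conifold is. It does not cover the resonant rate $\gamma=n/2$ of $T^*S^3$, or ALE spaces.

Section 2 collects the elliptic preliminaries. Section 3 constructs the flows, assuming a linear estimate that is proved in sections 4 and 5. Section 6 treats the Ricci and scalar curvatures, and section 7 verifies rigidity in the examples. The appendices list standard analytic facts and the order in which constants are chosen.

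## 2. Setup and Preliminaries

Tensors are $G$-invariant unless stated otherwise. We call $X$ *slow* if $\gamma<n/2$ and *fast* if $\gamma>n/2$. Set
$$\beta=\gamma_*-2+\theta,\qquad\text{so that}\qquad0<\beta<\min\big(\gamma_*,\tfrac{n-2}2\big).$$
Increasing $\theta$ and decreasing $\epsilon$ slightly preserves definition 1.1. We may therefore assume that $-\beta$ and the numbers $2j-\gamma_*-\epsilon$ are not indicial roots.

### 2.1. The shrinking family

Rescale $g_X$ so that $V=r\partial_r$ on $\{r\ge1\}$. Extend $r$ by $Vr=r$, with $r=0$ on the bounded forward orbits of $V$. This identifies $\{r>0\}\subset X$ with $\mathcal C$. Integrating $(\mathcal L_V-2)(g_X-g_{\mathcal C})=-Z$ gives $g_X-g_{\mathcal C}=O(r^{-\gamma})$. Let $\varrho$ be a smooth function equal to $r$ on $\{r\ge1\}$, with values in $[\frac12,1]$ elsewhere.

Let $\Phi_\lambda$ be the flow of $V$ for time $-\log\lambda$. For a 2-tensor $S$ write $S^{(\lambda)}=\lambda^2\Phi_\lambda^*S$. Define
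$$g_\lambda=g_X^{(\lambda)},\qquad\rho=\lambda\,\varrho\circ\Phi_\lambda\sim r+\lambda,\qquad Z^\lambda=\lambda^{-\gamma_*}Z^{(\lambda)}.$$
Since $\lambda\partial_\lambda S^{(\lambda)}=((2-\mathcal L_V)S)^{(\lambda)}$, a time-dependent scale $\lambda(t)$ gives
$$\partial_tg_\lambda=B'Z^\lambda,\qquad B=\lambda^{\gamma_*}/\gamma_* .\tag{2.1}$$

### 2.2. Indicial roots and correctors

Trivializing by parallel transport along rays, we have
$$L_{\mathcal C}=\partial_r^2+\tfrac{n-1}r\partial_r-r^{-2}A,$$
where $A$ is self-adjoint and elliptic on $\Sigma$. Let $\phi_i$ be an orthonormal eigenbasis. The two *roots* of $\phi_i$ are the numbers $a$ with $L_{\mathcal C}(r^a\phi_i)=0$. Their sum is $2-n$. By (a), $\phi$ is an eigentensor, and
$$L_{\mathcal C}(r^a\phi)=(a+\gamma)(a+n-2-\gamma)\,r^{a-2}\phi .\tag{2.2}$$

**Lemma 2.1.** *If $X$ is fast, each $\phi_i$ has a real root $a_i>-\beta$. If $X$ is slow, the same holds with the single exception of $\phi_0=\phi/\|\phi\|$, for which we set $a_0=-\gamma$.*

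*Proof.* By (A2), the number of exceptions is the index of $L_X$ at weight $-\beta$. The kernel is $\mathbb RZ$ by (b). The cokernel consists of the Jacobi fields that are $O(r^{2-n+\beta})$. By (a) and (b), it is $0$ in the slow case and $\mathbb RZ$ in the fast case. In the slow case both roots of $\phi$ lie below $-\beta$. ∎

Put $U_0=Z$. Let $\kappa_0=1$ in the slow case and $\kappa_0=0$ in the fast case.

**Lemma 2.2.** *For $j\ge1$ there are tensors $U_j$ and constants $\kappa_j>0$ with*
$$L_XU_j=U_{j-1},\qquad U_j=\kappa_jr^{2j-\gamma_*}\phi+O(r^{2j-\gamma_*-\epsilon}).$$

*Proof.* The expansion holds for $j=0$. Let $P_j$ be a smooth tensor equal to $r^{2j-\gamma_*}\phi$ near infinity. Except when $X$ is fast and $j=1$, the coefficient in (2.2) at $a=2j-\gamma_*$ is positive. Thus some $\kappa_j>0$ gives
$$U_{j-1}-\kappa_jL_XP_j=O(r^{2j-2-\gamma_*-\epsilon}).$$
By (a) and (b), the cokernel at weight $2j-\gamma_*-\epsilon$ vanishes, so (A2) provides the remainder.

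If $X$ is fast and $j=1$, the displayed bound holds for every $\kappa_1$, and the cokernel is $\mathbb RZ$. Green's formula gives $\langle L_XP_1,Z\rangle=(2+\gamma-\gamma_*)\|\phi\|^2>0$. We take $\kappa_1=\|Z\|_{L^2}^2/\langle L_XP_1,Z\rangle$. ∎

Set $U_j^\lambda=\lambda^{2j-\gamma_*}U_j^{(\lambda)}$, $U_j^0=\kappa_jr^{2j-\gamma_*}\phi$ and $Z^0=U_0^0$. Then $L_{g_\lambda}U_j^\lambda=U^\lambda_{j-1}$. For $j\ge0$, and with scale-invariant derivative bounds,
$$|U^\lambda_j|\lesssim\rho^{2j-\gamma_*},\qquad|\lambda\partial_\lambda U_j^\lambda|+1_{\{r\ge\lambda\}}|U_j^\lambda-U_j^0|\lesssim\rho^{2j-\gamma_*}(\lambda/\rho)^\epsilon.\tag{2.3}$$

### 2.3. The unstable modes

By lemma 2.1 and (A3), the positive spectral subspace of $L_X$ is spanned by finitely many exponentially decaying eigentensors $e_l$. They are orthogonal to $Z$. Fix a compactly supported $Y$ with $\langle Z,Y\rangle=1$ and $\langle e_l,Y\rangle=0$ for all $l$.

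On the cone, the tensors
$$\psi_{ij}(t)=r^{a_i}\phi_i\,\partial_t^j\big[(-t)^{-n/2-a_i}e^{r^2/4t}\big],\qquad t<0,\quad j\ge0,$$
solve $(\partial_t+L_{\mathcal C})\psi=0$. Let $\Lambda$ be the set of all pairs $(i,j)$, omitting $(0,0)$ in the slow case. Then
$$a_i+2j>-\beta\quad\text{and}\quad\textstyle\int_{\mathcal C}\langle Z^0,\psi_{ij}\rangle=0\qquad\text{for }(i,j)\in\Lambda.\tag{2.4}$$
Indeed, in the slow case $\int\langle Z^0,\psi_{00}\rangle$ is finite and independent of $t$, and $\psi_{0j}=\partial_t^j\psi_{00}$.

Choose $\theta'\in(\theta,\epsilon)$ so that
$$d=2k-\gamma_*+(2K-1)\theta'$$
differs from every $a_i+2j$. Put $\mu=d+\beta$ and $\nu=\frac14(2K-1)(\theta'-\theta)>0$. The set $\Lambda_-=\{(i,j)\in\Lambda:a_i+2j<d\}$ is finite. Fix compactly supported tensors $\zeta_{ij}$ on $\mathcal C$, for $(i,j)\in\Lambda_-$, dual to the corresponding $\psi_{ij}(-1)$.

## 3. The Approximate Solution and the Fixed Point Argument

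We first describe the plan. By (2.1), shrinking $g_X$ produces the error $B'Z^\lambda$. If $B$ is a multiple of $t^k$, the finite sum $\sum_jB^{(j)}U_j^\lambda$ cancels this error to leading order. We solve for the remainder modulo a term $b(t)Z^\lambda$, and then absorb $b$ by adjusting $B$. Negative and positive times are treated together. For $t>0$, all objects refer to $X^+$ and $M^+$.

### 3.1. The linear problem

All truncations of $X$ are diffeomorphic, so assume $\{r\le3\}\subset M$, and set $\rho=3$ on its complement. Fix a metric $g_\infty$ on $M\setminus\{r=0\}$ equal to $g_{\mathcal C}$ on $\{0<r\le3\}$. Let $\chi=\chi(r)$ be a cutoff equal to $1$ for $r\le1$ and to $0$ for $r\ge2$.

Let $I=[t_0,t_1]$ lie in $[-T,0)$ or in $(0,T]$. A *scale function* on $I$ is a Lipschitz function with $0<\lambda\le2|t|^K$ and $|t\lambda'|\le2K\lambda$. Given one, set
$$\hat g=\chi g_\lambda+(1-\chi)g_\infty,\qquad\sigma=(\rho^2+|t|)^{1/2},\qquad W=\rho^{-\beta}\sigma^\mu.$$
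Let $L$ be the Lichnerowicz Laplacian of $\hat g$. Write $[v]_j(x,t)$ for the scale-invariant spatial $C^{j,\alpha}$ norm of $v(t)$ on the ball of radius $c\rho$ about $x$, where $c$ is small and fixed. Define
$$\|v\|=\sup W^{-1}[v]_2,\qquad\|F\|'=\operatorname{ess\,sup}\rho^2W^{-1}[F]_0 .$$

We seek a tensor $v$ and a function $b\in L^\infty(I)$ with
$$(\partial_t-L)v+b(t)\chi Z^\lambda=F,\tag{3.1}$$
subject to three side conditions.

- **(S1)** $\langle v,Y^{(\lambda)}\rangle=0$ for all $t\in I$.
- **(S2)** $v(t_0)$ is a linear combination of the $\chi e_l^{(\lambda)}$ and, if $t_0<0$, of the $\zeta_{ij}^{(\sqrt{|t_0|})}$.
- **(S3)** At $t=t_1$ we have $\langle v,\chi e_l^{(\lambda)}\rangle=0$ for all $l$. If $t_1<0$, we also have $\int_{\lambda\le r\le1}\langle v,\psi_{ij}\rangle\,dV_{\mathcal C}=0$ for $(i,j)\in\Lambda_-$.

**Proposition 3.1.** *For small $T$, this problem has a unique solution for every $I$, $\lambda$ and $F$ with $\|F\|'<\infty$. With constants independent of $T$, $I$ and $\lambda$,*
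$$\|v\|\lesssim\|F\|',\qquad|b|\lesssim\|F\|'\lambda^{-\theta}|t|^{\mu/2},$$
$$|v(x,t)-v(x,t')|\lesssim\|F\|'\,W\big(|t-t'|/\rho^2\big)^{1-\theta/2}\quad\text{if }|t-t'|\le c\rho^2.\tag{3.2}$$

The proof is postponed to sections 4 and 5.

### 3.2. The approximate solution

Let $\eta\le1$ be small, and let $T$ be small depending on $\eta$. Implicit constants in this section do not depend on $\eta$. Put $B_0=\eta|t|^k/\gamma_*$ and
$$\mathcal B=\{b\in L^\infty(I):|b|\le\eta|t|^{k-1+\nu}\}.$$
Extend $b\in\mathcal B$ by zero, and define $\lambda$ by $\lambda^{\gamma_*}/\gamma_*=B_0+\int_0^tb$. Then $\lambda$ is a scale function, and
$$\lambda=\eta^{1/\gamma_*}|t|^K(1+O(|t|^\nu)).\tag{3.3}$$
With $\chi_t=\chi(r/\sqrt{|t|})$, define
$$h=\chi\Big[\sum_{j=1}^{k-1}B_0^{(j)}U_j^\lambda+B_0^{(k)}\big(\chi_tU_k^\lambda+(1-\chi_t)U_k^0\big)\Big]-2t\,Rc(g_\infty).\tag{3.4}$$
Here $Rc(g_\infty)$ vanishes on $\{0<r\le3\}$ and is extended by zero.

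The Ricci–DeTurck equation for $g=\hat g+w$, with background $\hat g$, reads
$$\partial_tg=-2Rc(\hat g)+Lw+Q(w),\qquad Q(w)=w*\nabla^2w+\nabla w*\nabla w+Rm*w*w,$$
where the coefficients depend smoothly on $w$. By (2.1), $g=\hat g+h+v$ solves it exactly when
$$(\partial_t-L)v+b\chi Z^\lambda=E+Q(h+v),\tag{3.5}$$
where $E=-2Rc(\hat g)-B_0'\chi Z^\lambda-(\partial_t-L)h$.

**Lemma 3.2.** *Let $H=\rho^{2-\gamma_*}\sigma^{2k-2}$. Then*
$$[h]_2\lesssim\eta H\lesssim\eta^{2/\gamma_*}\sigma^{4K-2},\qquad W\lesssim H,\qquad\|E\|'+\|Q(h)\|'\lesssim\eta .$$

*Proof.* The first inequality follows from (2.3). The second follows from $\gamma_*\ge2$ and $\rho\gtrsim\eta^{1/\gamma_*}\sigma^{2K}$. Next,
$$W/H=(\sigma/\rho)^\theta\sigma^{(2K-1)\theta'}.\tag{3.6}$$
This is bounded for $\rho\ge\sqrt{|t|}$, and is $O(\eta^{-\theta/\gamma_*}|t|^{2\nu})$ for $\rho\le\sqrt{|t|}$. Since $\theta'<2$, it also follows that $\|Q(h)\|'\lesssim\sup\eta^2H^2/W\lesssim\eta$.

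On $\{r\le1\}$, the identities $LU_j^\lambda=U_{j-1}^\lambda$ and $B_0^{(k+1)}=0$ make the sum defining $E$ telescope. Three kinds of terms remain:

- $B_0^{(j)}\partial_tU_j^\lambda$ for $1\le j<k$;
- $B_0^{(k)}\chi_t\partial_tU_k^\lambda$;
- terms involving $U_k^\lambda-U_k^0$, supported in $\{r\ge\sqrt{|t|}\}$.

By (2.3), each is $O(\eta\rho^{2-\gamma_*}\sigma^{2k-4}(\lambda/\rho)^\epsilon)$. Since $\lambda\lesssim\sigma^{2K}$ and $\theta'<\epsilon<2$,
$$\rho^2W^{-1}[E]_0\lesssim\eta\,(\rho/\sigma)^{2+\theta}(\lambda/\rho)^\epsilon\sigma^{-(2K-1)\theta'}\le\eta\,(\lambda/\sigma)^\epsilon\sigma^{-(2K-1)\theta'}\lesssim\eta .$$
Outside $\{r\le1\}$ we have $W\sim1$. There the last term of (3.4) cancels $-2Rc(g_\infty)$, leaving $[E]_0\lesssim\eta+T$. ∎

### 3.3. The fixed point argument

**Lemma 3.3.** *On every $I$ there are $b\in\mathcal B$ and $v$ satisfying (3.5) and (S1)–(S3), with $\|v\|\lesssim\eta$.*

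*Proof.* Fix $b\in\mathcal B$, and hence $\lambda$. By lemma 3.2, on any ball $\|v\|\le C\eta$ the map $v\mapsto Q(h+v)$ has Lipschitz constant $O(\eta^{2/\gamma_*})$. Proposition 3.1 and the contraction principle therefore give a unique solution $(v,\tilde b)$ with $\|v\|\lesssim\eta$ of
$$(\partial_t-L)v+\tilde b\chi Z^\lambda=E+Q(h+v)$$
and (S1)–(S3). By (3.3), $|\tilde b|\lesssim\eta^{1-\theta/\gamma_*}|t|^{k-1+2\nu}$. Thus $\tilde b\in\mathcal B$ for small $T$.

The set $\mathcal B$ is convex, and is compact and metrizable in the weak-$*$ topology. Suppose $b_m\to b$ in this topology. Then $\lambda_m\to\lambda$ uniformly and $\lambda'_m\to\lambda'$ weak-$*$. The $v_m$ are bounded in spatial $C^{2,\alpha}$ and uniformly Lipschitz in $t$, so a subsequence converges in $C^0(I;C^2)$.

The equation is affine in $(\lambda',\tilde b)$, so it passes to the limit, as do the side conditions. By uniqueness, $b\mapsto\tilde b$ is continuous. The Schauder–Tychonoff theorem gives a fixed point. ∎

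*Proof of theorems 1.2 and 1.3, apart from the claims on $Rc$ and $R$.* Apply lemma 3.3 on $[-T,t_1]$, and let $t_1\nearrow0$ along a subsequence. The compactness just used gives a solution $g=\hat g+h+v$ on $[-T,0)$ that satisfies (3.3) and
$$[g-\hat g]_2\lesssim\eta H\lesssim\eta^{2/\gamma_*}\sigma^{4K-2}.\tag{3.7}$$
By (3.2), $v(t)$ converges on $M\setminus\{r=0\}$ to a tensor $v_0$ with $[v_0]_2\lesssim\eta\rho^d$. Hence $g(t)$ converges there to
$$g(0)=g_\infty+\chi B_0^{(k)}U_k^0+v_0,$$
which differs from $g_{\mathcal C}$ by $O(r^{2k-\gamma_*})$ in the scale-invariant $C^2$ norm.

For positive times, replace $\eta$ by the number $\eta^+\sim\eta$ defined by
$$\eta^+\kappa_k^+\phi^+=(-1)^k\eta\kappa_k\phi.$$
It is positive by the hypothesis of theorem 1.3. The tensor $B_0^{(k)}U_k^0$ is then the same on both sides of $t=0$. Add $(1-\chi_t)v_0$ to $h$. Lemma 3.2 remains true, because $W\sim\rho^d$ on the support of this term.

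Apply lemma 3.3 on $[t_0,T]$ and let $t_0\searrow0$. By (S2) and the exponential decay of the $e_l$, the data $v(t_0)$ tend to zero locally uniformly off $\{r=0\}$. By (3.2), the limiting solution attains $g(0)$ at $t=0$.

By (A4), $g$ is smooth in space and locally Lipschitz in time for $t>-T$. This includes $t=0$, away from $\{r=0\}$. Pulling back along the DeTurck vector field gives a Ricci flow, and the Ricci flow equation then gives smoothness in time. We decrease $T$ slightly.

The bound in (3.7) tends to zero on every region $r\lesssim\sqrt{|t|}$. Moreover $\lambda\ll\sqrt{|t|}$, and $\{r\le s\}$ has diameter $O(s+\lambda)$. Together with interior estimates, this proves (1) and (2). Finally, $|Rm|\lesssim\rho^{-2}$, and $X$ is not flat because $Z\neq0$. Hence $\max|Rm|\sim\lambda^{-2}$. ∎

## 4. Pointwise Estimates

In the slow case, the pointwise bound on $b$ is too weak to control $bZ^\lambda$ where $r\gg\lambda$. We estimate its time integral instead.

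**Lemma 4.1.** *Suppose $(v,b)$ satisfies (3.1), (S1) and (S2). Let $\mathcal N=\sup|v|/W+\|F\|'$. Then the estimates of proposition 3.1 hold with $\mathcal N$ in place of $\|F\|'$. In the slow case, moreover,*
$$\Big|\int_t^{t'}b\,\Big|\lesssim\mathcal N|t|^{\mu/2}|t-t'|^{1-\theta/2}\qquad\text{for }t,t'\in I,\ |t'|\le|t|.\tag{4.1}$$

*Proof. Step 1: the bound on $b$.* Write $v=\tilde v^{(\lambda)}$ and $F=\tilde F^{(\lambda)}$. On $\{r\le1/\lambda\}\subset X$, equation (3.1) becomes
$$\lambda^2\partial_t\tilde v+\lambda\lambda'(2-\mathcal L_V)\tilde v=L_X\tilde v-\lambda^{2-\gamma_*}bZ+\lambda^2\tilde F,\tag{4.2}$$
where $|\lambda\lambda'|\lesssim|t|^{2K-1}$. Pair this with $Y$. The first term drops out by (S1). Integration by parts gives $\lambda^{2-\gamma_*}|b|\lesssim\mathcal N\lambda^{-\beta}|t|^{\mu/2}$, which is the asserted bound.

*Step 2: proof of (4.1).* By dyadic summation we may assume $s^2=|t-t'|\le|t|/2$. If $s\le C\lambda$, step 1 suffices. Otherwise choose a nonzero $f\ge0$ in $C_c^\infty(1,2)$, and put
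$$\omega(t)=\frac{f(r/s)\phi}{\int_{\mathcal C}\langle Z^{\lambda(t)},f(r/s)\phi\rangle}.$$
For large $C$, (2.3) shows that the denominator is comparable to $s^{n-\gamma}$ and has logarithmic derivative $O(1/|t|)$. Hence
$$|\omega|+s|\nabla\omega|+s^2|\nabla^2\omega|+s^2|\partial_t\omega|\lesssim s^{\gamma-n}.$$
Pair (3.1) with $\omega$, integrate from $t$ to $t'$, and move all derivatives onto $\omega$. This gives $|\int b|\lesssim\mathcal Ns^{\gamma-\beta}|t|^{\mu/2}$. Since $\gamma-\beta=2-\theta$, we obtain (4.1).

*Step 3: derivative estimates.* Consider a parabolic cylinder of size a small multiple of $\rho$, intersected with $M\times I$. On it, $\rho$ and $W$ vary by bounded factors, and $\rho^2[\partial_t\hat g]_2\lesssim1$.

In the fast case, step 1 and (2.3) give
$$[b\chi Z^\lambda]_0\lesssim\mathcal NW\rho^{-2}(\lambda/\rho)^{\epsilon-\theta}.\tag{4.3}$$
In this case set $p=0$.

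In the slow case, let $p$ be the primitive of $b$ that vanishes at the time in the cylinder closest to $0$. By (4.1), $|p|\lesssim\mathcal N|t|^{\mu/2}\min(|t|,\rho^2)^{1-\theta/2}$. Using $\mu>\theta$, we obtain
$$[p\chi Z^\lambda]_2\lesssim\mathcal NW,\qquad[p\chi\,\partial_tZ^\lambda]_0\lesssim\mathcal NW\rho^{-2}(\lambda/\rho)^\epsilon.\tag{4.4}$$

In both cases, $w=v+p\chi Z^\lambda$ satisfies $|w|+\rho^2[(\partial_t-L)w]_0\lesssim\mathcal NW$.

At the initial time we have $[v(t_0)]_2\lesssim\mathcal NW$. To see this, first bound the coefficients of the $e_l$ in (S2) by restricting to $r\lesssim\lambda$, where the $\zeta_{ij}$ terms vanish. Then bound the remaining coefficients on $r\sim\sqrt{|t_0|}$.

Now (A4) gives $[w]_2+\rho^2|\partial_tw|\lesssim\mathcal NW$ on a smaller cylinder. Subtracting $p\chi Z^\lambda$ and using (4.1) proves the remaining estimates. ∎

## 5. Liouville Theorems and the Linear Estimate

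### 5.1. The inner region

**Lemma 5.1.** *Let $v$ solve $\partial_tv=L_Xv-b(t)Z$ on a closed interval of $\mathbb R$ with endpoints $-\infty\le s_0\le s_1\le\infty$. Assume that $b$ is bounded, $[v]_2\lesssim\varrho^{-\beta}$, and $\langle v,Y\rangle=0$. Assume also that $v(s_0)\in\operatorname{span}\{e_l\}$ if $s_0$ is finite, and that $v(s_1)\perp e_l$ for all $l$ if $s_1$ is finite. Then $v=0$.*

*Proof.* Each $\langle v,e_l\rangle$ is a multiple of a growing exponential. It vanishes, either by the terminal condition or by boundedness.

If $s_0$ is finite, it follows that $v(s_0)=0$. Uniqueness of bounded solutions gives $v=-(\int_{s_0}^tb)Z$, and $\langle v,Y\rangle=0$ gives $v=0$.

Let $s_0=-\infty$. Since $L_XZ=0$, the tensors $f_j=L_X^jv$, $j\ge1$, satisfy
$$\partial_tf_j=L_Xf_j=f_{j+1}.$$
Interior estimates give $|f_j|\lesssim\varrho^{-\beta-2j}$. For large $j$, the tensor $f_j$ is thus bounded in $L^2$, and it lies in the subspace where $L_X\le0$. By the spectral theorem, $\|f_{j+1}(t)\|_{L^2}\lesssim(t-s)^{-1}$ for all $s<t$. Hence $f_{j+1}=0$.

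It follows that $f_1$ is a bounded polynomial in $t$, and so a static Jacobi field. By (b), $L_Xv=cZ$ for a constant $c$. In the slow case $c=0$ because $\beta+2>\gamma$. In the fast case $\beta+\gamma>n-2$, so integration by parts gives $c\|Z\|^2=\langle v,L_XZ\rangle=0$. Now (b) and $\langle v,Y\rangle=0$ give $v=0$. ∎

### 5.2. The conical region

**Lemma 5.2.** *Let $v$ and $p(t)$ be continuous, with $\partial_t(v+pZ^0)=L_{\mathcal C}v$ in distributions on $\mathcal C$. Assume $|v|\lesssim r^{-\beta}(1+r)^\mu$, locally uniformly in time. For any $s$, the moments*
$$m_{ij}=\int_{\mathcal C}\langle v(t),\psi_{ij}(t-s)\rangle,\qquad(i,j)\in\Lambda,$$
*are independent of $t<s$. If they all vanish, then $v(t)=0$ for $t<s$.*

*Proof.* Test the equation with $\psi_{ij}(t-s)$, cut off at $r\sim\delta$. The cutoff error from $v$ is $O(\delta^{n-2+a_i-\beta})$. This tends to zero: for $a_i>-\beta$ because $2\beta<n-2$, and for $a_0=-\gamma$ because $\theta<n-2\gamma$. The terms containing $Z^0$ tend to zero by (2.4). Thus the moments are constant.

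Suppose they vanish, and write $v=\sum v_i\phi_i$. Then $r^{-a_i}v_i$ is orthogonal to all even polynomials for the measure $r^{n-1+2a_i}e^{-r^2/4(s-t)}dr$, so it vanishes.

The one exception is $i=0$ in the slow case. There the same argument applies after subtracting a constant, so $v_0=c(t)r^{-\gamma}$. The bound near $r=0$ and $\beta<\gamma$ force $c=0$. ∎

### 5.3. Proof of proposition 3.1

By lemma 4.1, the estimates reduce to the bound $\sup|v|/W\lesssim\|F\|'$.

Suppose this bound fails. Then there is a sequence of solutions with $T\to0$, $\|F\|'\to0$ and $\sup|v|/W=1$. Choose points $(\bar x,\bar t)$ where $|v|\ge W/2$, and let $\bar\rho=\rho(\bar x,\bar t)$. Rescale parabolically by $\bar\rho$, and divide $v$ by $W(\bar x,\bar t)$. Lemma 4.1 gives local compactness up to the endpoints of the time intervals. After passing to a subsequence, one of four cases occurs.

*Case 1: $\bar\rho\lesssim\lambda(\bar t)$.* Center time at $\bar t$ and use (4.2). On bounded rescaled time intervals, $\lambda$ and $|t|$ vary by factors $1+o(1)$. The limit is nonzero and satisfies the hypotheses of lemma 5.1, by (S1)–(S3). This is a contradiction.

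In the remaining cases $\bar\rho\gg\lambda(\bar t)$. Whenever the rescaled initial time stays at a finite distance, the $e_l$ terms in (S2) disappear in the limit by exponential decay.

*Case 2: $\bar\rho^2\gg\max(|\bar t|,|t_0|)$.* The $\zeta_{ij}$ terms vanish at $\bar x$. So (3.2), with $\mathcal N$ in place of $\|F\|'$, gives $|v|=o(W)$ at $(\bar x,\bar t)$. This is a contradiction.

In the last two cases $\bar\rho\to0$. By (2.3), (4.1), (4.3) and (4.4), the limit is a nonzero solution on $\mathcal C$ as in lemma 5.2.

*Case 3: $\lambda(\bar t)\ll\bar\rho\ll\sqrt{|\bar t|}$.* Center time at $\bar t$. The limit satisfies $|v|\le r^{-\beta}$. Take $s=1$ in lemma 5.2. If the limit has a finite initial time, it vanishes at that time. Otherwise (2.4) gives
$$|m_{ij}|\lesssim(1-t)^{-(\beta+a_i+2j)/2}\to0\qquad\text{as }t\to-\infty.$$
In either event all moments vanish, a contradiction.

*Case 4: $|\bar t|\lesssim\bar\rho^2\lesssim\max(|\bar t|,|t_0|)$.* Do not translate time. The limit satisfies $|v|\lesssim r^{-\beta}(r^2+|t|)^{\mu/2}$ on an interval with endpoints $s_0\le s_1$. For positive times, $v(s_0)=0$, so lemma 5.2 gives $v=0$.

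For negative times, $s_0<0$ and $s_1\le0$. Taking $s=0$ gives
$$|m_{ij}|\lesssim|t|^{(d-a_i-2j)/2}.\tag{5.1}$$
The moments in $\Lambda_-$ vanish: by (5.1) if $s_1=0$, and by (S3) and dominated convergence if $s_1<0$. If $s_0=-\infty$, then (5.1) kills all the other moments. If $s_0$ is finite, then $v(s_0)$ is a combination of the rescaled $\zeta_{ij}$ whose moments in $\Lambda_-$ vanish, so $v(s_0)=0$. Again $v=0$, a contradiction.

This proves the estimates, and hence uniqueness.

For existence, pair (4.2) with $Y$. This expresses $b(t)$ as a bounded linear functional of $v(t)$ and $F(t)$ in $C^0$. With that substitution, (3.1) is solvable from any data in (S2), and it preserves (S1). The conditions (S3) are then a square linear system for the coefficients in (S2). The system is injective by uniqueness, and therefore solvable. ∎

## 6. Scalar Curvature Behavior

We now finish the proofs of theorems 1.2 and 1.3, working in the DeTurck gauge.

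### 6.1. The Ricci tensor

By (3.7),
$$|Rc|\lesssim1+\eta\rho^{-\gamma_*}\sigma^{2k-2}\lesssim1+\eta^{2/\gamma_*}\rho^{-2}.\tag{6.1}$$
From here on, constants may depend on $\eta$. The first bound gives $|Rc|\lesssim|t|^{-1}$.

On compact subsets of $X$, (3.3), (3.4) and (3.6) show that the rescaled metric is
$$g_X+\frac{K\lambda^2}t\,(U_1+o(1))\qquad\text{in }C^2.$$
The 1-form $\operatorname{div}U_1-\frac12d\operatorname{tr}U_1$ is harmonic and $O(r^{1-\gamma_*})$, so it vanishes. The linearized Ricci tensor of $U_1$ is therefore $-\frac12L_XU_1=-\frac12Z$. Consequently
$$|t||Rc|\to\tfrac K2|Z|\quad\text{locally on }X.\tag{6.2}$$
This proves (3) on both sides of $t=0$.

### 6.2. Before the singular time

Let $P=\partial_t-g^{ab}\hat\nabla_a\hat\nabla_b$, so that $PR=2|Rc|^2$. In particular, $R$ is bounded below for $t<0$.

Let $f>0$ solve $\Delta f=-\varrho^{-3}$ on $X$ with $f=O(r^{-1})$, and put $f_\lambda=f\circ\Phi_\lambda$. Then $\Delta_{g_\lambda}f_\lambda=-\lambda\rho^{-3}$ and $|\partial_tf_\lambda|\lesssim\lambda/(\rho|t|)$. The Laplacian term dominates where $\rho\le c\sqrt{|t|}$. Since $g-\hat g$ is small, we get
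$$P(\chi f_\lambda)\ge\tfrac14\chi\lambda\rho^{-3}-C|t|^{K-3/2}.$$

Let $\Theta=\max(1,|t|^{2K-2})$. Apply (6.1) separately on $r\le\sqrt{|t|}$ and on its complement. Using $2\gamma_*\ge3$, we obtain
$$|Rc|^2\lesssim1+\Theta\big(\chi\lambda\rho^{-3}+|t|^{K-3/2}\big).$$
For $t<0$ the function $\Theta$ is nondecreasing. Hence, for $1\ll C_1\ll C_2$,
$$\bar R=C_1\Theta\chi f_\lambda+C_2\Big(1+\int_{-T}^t\big(1+\Theta(s)|s|^{K-3/2}\big)ds\Big)$$
is an upper barrier for $R$. Since $K>\frac12$, this gives $R\lesssim\Theta$.

Conversely, (6.2) gives $PR\gtrsim t^{-2}$ on a parabolic cylinder of size comparable to $\lambda$. Comparison on that cylinder yields $\max R+C\gtrsim\lambda^2t^{-2}\sim|t|^{2K-2}$. This proves (4).

### 6.3. After the singular time

Assume $k\ge\gamma_*$, so that $\Theta=1$. Then $\bar R$, with its integral starting at $0$, is a bounded supersolution for $t>0$.

By (6.1), $R$ is bounded outside $\{r\le\sqrt t\}$. For large $C_2$, the functions $(R-\bar R)_+$ and $(-R-C_2)_+$ are therefore subsolutions of $P$ supported in $\{r\le\sqrt t\}$. Let $w$ be either one. By (6.1) and $2\gamma_*<n$, we have $\int w^2\to0$ as $t\searrow0$. Moreover,
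$$\frac d{dt}\int w^2\le-2\int|\nabla w|^2+\int|R|w^2\le C\int w^2 .$$
The last step uses the second bound in (6.1), the smallness of $\eta$, and Hardy's inequality $\int\rho^{-2}w^2\lesssim\int|\nabla w|^2$ on $(X,g_\lambda)$. Thus $w=0$, and $R$ is bounded. ∎

## 7. Examples

### 7.1. The conifold

The metric of [CO90] on $X=\mathcal O(-1)^{\oplus2}\cong S^2\times\mathbb R^4$ is, in the form given in [PT00],
$$g_X=f^{-1}dx^2+\tfrac19fx^2\vartheta^2+\tfrac16x^2g_1+\big(\tfrac16x^2+1\big)g_2,\qquad f=\frac{x^2+9}{x^2+6}.$$
Here $g_1,g_2$ are unit round metrics on $S^2$, and $\vartheta$ is a connection form of period $4\pi$. A direct computation gives
$$u=\tfrac12x^2,\qquad V=fx\partial_x,\qquad r=x(1+O(x^{-2})),\qquad Z=g_2-g_1+O(r^{-4}).$$
Thus (a) holds with $\gamma=2$ and any $\epsilon<2$. The other small resolution interchanges $g_1$ and $g_2$, and so reverses the sign of $\phi$. Corollary 1.4 now follows from the next lemma, which gives (b) with $G$ trivial and $\theta=2-\delta$.

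**Lemma 7.1.** *For small $\delta>0$, the Jacobi fields on $X$ that are $O(r^{-2+\delta})$ form a space of dimension at most one.*

*Proof.* Decaying harmonic 1-forms vanish by the Bochner formula. We need two more vanishing statements.

(i) *An exact, coclosed 2-form that is $O(r^{-2+\delta})$ vanishes.* Radial integration gives a primitive that is $O(r^{-1+\delta})$. Adding the differential of an $O(r^\delta)$ function makes the primitive coclosed. It is then harmonic and decaying, hence zero. In particular, closed and coclosed 2-forms that are $O(r^{-3+\delta})$ vanish, because $H^2(X)\to H^2(\Sigma)$ is injective.

(ii) *A closed and coclosed 3-form $\alpha=O(r^{-3+\delta})$ vanishes.* By (A2), its term of order $r^{-3}$ is $\alpha_1+\frac{dr}r\wedge\alpha_2$, with $\alpha_1,\alpha_2$ harmonic on $\Sigma$. Since $H^3(X)=0$, both $\alpha$ and $*\alpha$ are exact, so $\alpha_1=\alpha_2=0$. Thus $\alpha$ decays at a rate faster than $r^{-3}$ and has a primitive that is $O(r^{-2})$. Integration by parts gives $\alpha=0$.

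On a Calabi–Yau threefold, a Jacobi field corresponds under parallel bundle maps to a harmonic real $(1,1)$-form together with a harmonic primitive $(2,1)$-form. Let $\alpha=O(r^{-2+\delta})$ be either of these. The decay justifies
$$\|d^*d\alpha\|^2=-\langle d^*d\alpha,dd^*\alpha\rangle=0.$$
So $d\alpha$ and $d^*\alpha$ are closed, coclosed and $O(r^{-3+\delta})$. They vanish by the statements above, applied after a Hodge star in degree four. By (i), the $(1,1)$-form is then determined by its class in $H^2(X)=\mathbb R$.

Suppose the $(2,1)$-form is nonzero. By (ii) and (A2), its leading term is a nonzero closed and coclosed $(2,1)$-form $\alpha_0$ on $\mathcal C$ with $\mathcal L_{r\partial_r}\alpha_0=c\alpha_0$, where $0<c\le1+\delta$.

The Reeb field $\xi=Jr\partial_r$ has period $4\pi/3$. Passing to a Fourier component, we may assume $\mathcal L_\xi\alpha_0=iq\alpha_0$ with $q\in\frac32\mathbb Z$. In particular $q\ne c$. The $(2,0)$-form $\omega=\iota_{r\partial_r+i\xi}\alpha_0$ satisfies
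$$d\omega=(c-q)\alpha_0.$$
Thus $\bar\partial^*\bar\partial\omega=0$, so $\omega$ is harmonic and nonzero.

The holomorphic volume form turns $\omega$ into a homogeneous harmonic 1-form of order $r^{c-2}$. On a Ricci-flat six-dimensional cone, the Laplacian on 1-forms is the rough Laplacian, which has no indicial roots in $(-4,0)$. This is a contradiction. ∎

### 7.2. Cohomogeneity one metrics

*Proof of corollary 1.5.* For the manifolds in the table, in order, take $G$ to be
$$SU(2)^3\rtimes\mathbb Z_2,\quad SO(5),\quad SU(3)\times\mathbb Z_2,\quad Sp(2)\times Sp(1),\quad O(m+1)\times\mathbb Z_2,\quad O(p+1)\times O(q+1).$$
The first $\mathbb Z_2$ exchanges the two $SU(2)$ factors that act on the zero section. The other two act by $-1$ on the fibers.

Except in the Stenzel case, the tangent space of a principal orbit has two inequivalent irreducible summands. The invariant symmetric 2-tensors at a principal point are then spanned by $dr^2$ and the metrics $g_1,g_2$ on these summands. In the Stenzel case there is one more, $(J\,dr)^2$.

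Let $f_1,f_2$ be the warping functions of $g_1,g_2$. In each case
$$V\log(f_1/f_2)=(c+o(1))\,r^{-\gamma},\qquad c\ne0,\tag{7.1}$$
with the stated $\gamma$. For the Bryant–Salamon metrics, $(f_1/f_2)^2$ is a multiple of $1-x^{-\gamma}$ with $x\sim r$ [BS89, GPP90]. For the Stenzel metrics, $f_1/f_2=\tanh(s/2)$ with $e^s\sim r^{2m/(m-1)}$ [St93]. The Böhm case is treated below.

Let $\Gamma\sim r^{2-n}$ be the invariant harmonic function on the complement of the singular orbit. On that complement, the following are Jacobi fields:
$$\Gamma g_X,\qquad\nabla^2\Gamma,\qquad\text{and, in the Stenzel case, }\nabla^2\Gamma(J\cdot,J\cdot).$$
Call their span $\mathcal F$. No nonzero element of $\mathcal F$ is bounded near the singular orbit. Indeed, the trace detects the first field. The leading singularities of the other two lie in the normal and tangential directions respectively.

At infinity, these fields account for all eigentensors of $A$ except one, which we call $\phi$. Their eigenvalues are $0$ and $2n$, so their other roots are $0$ and $2$. Their leading terms do not distinguish $g_1$ from $g_2$, so $\phi$ does. By (7.1) and (A2), $Z$ has the expansion (a). Both roots of $\phi$ lie in $(2-n,0)$.

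The decaying solutions of the invariant Jacobi ODE, modulo $\mathcal F$, thus form a plane on which the Wronskian is nondegenerate. The decaying solutions that are smooth on $X$ inject into this plane. They are isotropic by Green's formula, so they are spanned by $Z$. This proves (b).

It remains to find the rate of the Böhm metric $ds^2+\varphi^2g_{S^p}+\psi^2g_{S^q}$. Put
$$y=\frac{(p-1)\psi^2}{(q-1)\varphi^2},\qquad z=\frac{\psi\varphi_s}{\varphi\psi_s}.$$
With $'=d/d\log\psi$, the Ricci-flat equations give
$$y'=2(1-z)y,\qquad z'=\frac{q-1}{\psi_s^2}(y-z),\qquad\frac{q-1}{\psi_s^2}=\frac{q(q-1)+2pqz+p(p-1)z^2}{q+py}.$$
The trajectory runs from $(0,0)$ to $(1,1)$ [B99]. The latter point is a node with eigenvalues $-\gamma_\pm$, where $2<\gamma_-\le3$ and $\gamma_+>n/2$. This gives (7.1) with $\gamma\in\{\gamma_-,\gamma_+\}$.

Now let $q\ge9$. The equation $\psi\psi_{ss}=(q-1)(1-\psi_s^2)-pz\psi_s^2$ gives $\psi_s\le1$. The trajectory starts with $z\approx\frac{q-1}{q+1}y$, inside the region
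$$1-y<1-z<2(1-y).$$
It cannot leave this region. On the first boundary, $(y-z)'=2(1-z)y>0$. On the second, $(1-2y+z)'\ge(1-y)(q-1-8y)>0$. Within the region $(\log(1-y))'>-4$, which excludes $\gamma_+$. ∎

## Appendix A. Analytic Facts

**(A1) The chart.** The scalar Laplacian on $X$ is surjective at non-indicial weights above $2-n$. This provides $u$, after decreasing $\delta$, and the function $f$ of section 6. The properties of $Z$ follow from the identities $L_X\nabla^2=\nabla^2\Delta$ and $\operatorname{div}\nabla^2=d\Delta$ on a Ricci-flat manifold.

Since $V-r\partial_r=O(r^{1-\delta})$, the maps $\Phi_\lambda$ followed by dilation by $\lambda$ converge near infinity as $\lambda\to0$. The limit is asymptotic to the identity and conjugates $V$ to $r\partial_r$.

**(A2) Weighted elliptic theory** [LM85]. Suppose $a$ is not the real part of an indicial root. Then $L_X:C_a^{2,\alpha}\to C^{0,\alpha}_{a-2}$ is Fredholm, where the subscript denotes growth $r^a$. Its range is the annihilator of the Jacobi fields that are $O(r^{2-n-a})$. As $a$ increases, the index increases by the number of roots crossed, counted with multiplicity.

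By duality, for $a>\frac{2-n}2$ the index equals the number of eigentensors $\phi_i$ whose roots have real part in $(2-n-a,a)$. Solutions have leading terms at infinity that solve the equation on the cone, with remainders smaller by a power of $r$. This last statement also holds for $d+d^*$, whose roots are real and whose leading terms are homogeneous.

**(A3) Finite index.** If all roots are real, then $A\ge-\frac14(n-2)^2$. Hardy's inequality in the variable $\log r$ gives
$$-\langle L_{\mathcal C}v,v\rangle\gtrsim\int\frac{|\nabla v|^2+r^{-2}|v|^2}{\log^2r}$$
for $v$ supported far out. This absorbs $g_X-g_{\mathcal C}=O(r^{-\gamma})$, so the same bound holds for $L_X$. A partition of unity then gives
$$-\langle L_Xv,v\rangle\ge c\int_\Omega|\nabla v|^2-C\int_\Omega|v|^2$$
for a compact domain $\Omega$. By Rellich's theorem, the positive spectral subspace of $L_X$ is finite dimensional. Its eigentensors decay exponentially because $|Rm|\to0$.

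**(A4) Schauder estimates** [Br69, L00]. Consider a uniformly parabolic equation whose coefficients and right side are bounded and measurable in time, with values in spatial $C^\alpha$. Then spatial $C^{2,\alpha}$ estimates hold in the interior. They also hold up to the initial time for $C^{2,\alpha}$ data, and the Cauchy problem is solvable in this class. By interpolation, the same is true for systems with scalar principal part. Higher spatial regularity follows by taking difference quotients.

## Appendix B. Constants

The constants are chosen in the following order.

- $n,\gamma,\gamma_*,\theta,\epsilon$ and $\beta=\gamma_*-2+\theta$ come from $X$. The Hölder exponent $\alpha\in(0,1)$ is arbitrary.
- $k>\gamma_*/2$ is an integer, and $K=k/\gamma_*$.
- $\theta'\in(\theta,\epsilon)$ is generic, and determines $d$, $\mu$ and $\nu$.
- $M$ and $g_\infty$ are fixed. The constants in proposition 3.1 depend only on the data so far.
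- $\eta\ll1$ depends on the above, and on $X^+$.
- $T\ll1$ depends also on $\eta$.
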